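\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}

\begin{document}

\title{Quasicrystalline ground states for radial pair potentials in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study identical classical particles in $\R^3$ with a radial pair interaction. The crystallization conjecture predicts that, for potentials of Lennard-Jones type, the configurations of least energy become periodic as the number $N$ of particles grows. We construct smooth potentials with an $r^{-12}$ core, an attractive $r^{-6}$ tail, a single minimum and a single inflection point, for which no periodic configuration attains the ground state energy per particle. The ground states are stackings of triangular layers, in an order prescribed by an irrational rotation. All but $O(N^{2/3})$ particles of a minimizer see such a stacking around them. We also give a smooth potential of finite range without periodic ground states. The proof localizes the energy on defects and on layered regions, where it reduces to a one-dimensional spin chain.
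\end{abstract}

\section{Introduction and main results}

The periodic arrangement of atoms in cold solids is a basic fact of physics which still has no general explanation \cite{BL,Ra87}. In its simplest form, the crystallization conjecture concerns $N$ identical particles with a radial pair potential of Lennard-Jones type. It asserts that the minimizers of the energy approach a periodic configuration as $N\to\infty$. Positive results include the Lennard-Jones chain \cite{GR}, and sticky or narrow-well potentials in the plane \cite{HR,Th}. In three dimensions, Flatley and Theil \cite{FT} obtained the face-centered cubic (fcc) lattice by adding a three-body term to a narrow-well pair potential.

The conjecture comes with no agreed hypothesis on the potential, and one may ask whether the Lennard-Jones shape, or a finite range, is enough. The known obstructions do not decide this. Hamrick and Radin \cite{HaR} destroyed periodicity on the line by means of an oscillating perturbation. Radin \cite{Ra86} found a planar mixture of several species without periodic ground states. The band-limited potentials of S\"ut\H{o} \cite{Su} have aperiodic ground states, but periodic ones as well. Non-periodic ground states are also known for lattice gases \cite{BB,EKM}. For one species in space, there is numerical evidence of quasicrystals for oscillating potentials \cite{Dz,EDPG}, and of long-period stackings for truncated Lennard-Jones potentials \cite{POB}. We know of no earlier proof that identical particles with a radial pair potential in $\R^3$ can have ground states which fill space and are never periodic.

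In this paper we show that neither the shape nor a finite range implies crystallization. The strategy is taken from the proof by Giuliani and Seiringer \cite{GS} that Ising models with competing interactions have striped ground states. There, each corner of a domain wall costs an energy of order one, and regions without corners are quasi-one-dimensional. The errors made in reducing these regions to a one-dimensional problem are so small that the corners pay for them. Here missing bonds take the place of corners, and a theorem of Hales \cite{Ha} shows that regions without them are layered.

Three more ideas are borrowed. The control of long bonds by short ones through rigidity goes back to \cite{Th,FT}. The use of a compactly supported Fourier transform to make many structures degenerate is due to S\"ut\H{o} \cite{Su}. Finally, our one-dimensional problem is not solved by reflection positivity, as in \cite{GS}, but by forbidding certain distances, in the spirit of \cite{EKM}.

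We now describe the model. For $V:(0,\infty)\to\R$ and a finite set $X\subset\R^3$, let
\begin{equation}
E(X)=\sum_{\{x,y\}\subset X}V(|x-y|),\qquad E_N=\inf_{\#X=N}E(X).
\end{equation}
The energy of a particle $x\in X$ is $\frac12\sum_{y\ne x}V(|x-y|)$. A set is \emph{periodic} if it is a nonempty finite union of translates of a lattice of rank three, and $e(X)$ then denotes its mean energy per particle. Two sets are \emph{$(R,\sigma)$-close at $x$} if every point of either set within distance $R$ of $x$ lies within distance $\sigma$ of the other set. \emph{Local convergence} means eventual $(R,\sigma)$-closeness at the origin, for all $R,\sigma>0$.

Let $\Lambda\subset\R^2\times\{0\}$ be the triangular lattice of unit spacing, $v$ the center of a unit triangle of $\Lambda$ with a vertex at $0$, and $h=\sqrt{2/3}$. Given $t:\Z\to\Z/3\Z$ with $t_i\ne t_{i+1}$ for all $i$, put
\begin{equation}
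B(t)=\bigcup_{i\in\Z}\big(\Lambda+t_iv+(0,0,ih)\big).
\end{equation}
An isometric copy of $B(t)$ is called a \emph{Barlow stacking}. The layer $i$ and its sites are \emph{hexagonal} if $t_{i-1}=t_{i+1}$, and \emph{cubic} otherwise. The type of a site can be read off from its twelve nearest neighbors. All layers are cubic in the fcc lattice, and all are hexagonal in the hexagonal close packing (hcp).

Fix an irrational $\gamma\in(\frac13,\frac12)$. We call $t$, and the isometric copies of $B(t)$, \emph{Sturmian} if the circle $\R/\Z$ can be cut into three closed arcs $I_0,I_1,I_2$ of length $\frac13$ such that $i\gamma\in I_{t_i}$ for all $i$. An example is $t_i=\lfloor3i\gamma\rfloor$ mod $3$. By equidistribution, the fraction of hexagonal sites in a Sturmian stacking is $6\gamma-2$. This number is irrational, so no Sturmian stacking is periodic.

\begin{theorem}\label{thm1}
Let $\gamma\in(\frac13,\frac12)$ be irrational and let $q>4$ (for instance $q=6$). There is a smooth potential $V$ on $(0,\infty)$, with
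\[
V(r)\sim Ar^{-12}\ \ (r\to0),\qquad V(r)\sim-A'r^{-q}\ \ (r\to\infty),\qquad A,A'>0,
\]
such that $V'$ and $V''$ each have exactly one zero, and such that the following holds for some $e_*<0$.
\begin{enumerate}
\item[(a)] Every particle of a Sturmian stacking has energy $e_*$, and $e_*N\le E_N\le e_*N+CN^{2/3}$.
\item[(b)] For all $R,\sigma>0$ there is $C_{R,\sigma}$ such that every finite set $X$ is $(R,\sigma)$-close to some Sturmian stacking at each of its particles, with at most $C_{R,\sigma}(E(X)-e_*\#X)$ exceptions.
\item[(c)] Every periodic $X$ has $e(X)>e_*$. No periodic set is a local limit of isometric copies of $N$-particle minimizers.
\end{enumerate}
\end{theorem}

The infinite range is natural in this construction, since spin chains of finite range always have periodic ground states \cite{RS}. If the shape of $V$ is not prescribed, the range can be made finite by a different mechanism.

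\begin{theorem}\label{thm2}
There is a smooth, compactly supported potential $V$ on $[0,\infty)$ such that $E_N/N\to-6$, every particle of a certain uniformly discrete and relatively dense set has energy $-6$, and $e(X)>-6$ for every periodic $X$.
\end{theorem}

Both theorems concern zero pressure and specially tuned potentials. We do not claim that the conclusions survive general perturbations of $V$, and they say nothing about the $12$--$6$ potential itself.

Theorem \ref{thm1} follows from a lower bound on the energy of an arbitrary configuration, Theorem \ref{thm3} below. Its statement requires some preparation.

\subsection{On defects and layers}

\subsubsection{Bonds and their cost}

Let $\delta\in(0,\frac1{10})$ be a small absolute constant. A set is \emph{separated} if all its distances exceed $1-\delta$. Two of its particles form a \emph{bond}, written $x\sim y$, if $|x-y|<1+\delta$. The kissing number of $\R^3$ is twelve \cite{SW}. By compactness, for small $\delta$ no particle of a separated set has more than twelve bonds. We define
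\begin{equation}
c(x)=12-\#\{y:y\sim x\}+\sum_{y\sim x}(|x-y|-1)^2\ge0,
\end{equation}
and
\[
\CC(X)=\sum_{x\in X}c(x),\qquad s_m(x)^2=\sum_{y\in X:\,|y-x|\le m}c(y).
\]
We use the following theorem of Hales \cite{Ha}, whose proof is computer-assisted (see also \cite{BS}). \emph{If a nonempty subset of $\R^3$ has all distances at least $1$, and each of its points has twelve others at distance $1$, then it is a Barlow stacking.}

\begin{lemma}\label{lm:limit}
Let $X_m\ni0$ be separated sets with $s_m(0)^2\le1/m$. Then a subsequence converges locally to a Barlow stacking. Consequently, given $R$ and $\sigma$, for all large $m$ every separated set is $(R,\sigma)$-close to a Barlow stacking at each particle with $s_m(x)^2\le1/m$.
\end{lemma}

\begin{proof}
Separated sets are sequentially compact under local convergence. For $m>1$, each particle of $X_m$ within distance $m$ of $0$ has twelve bonds, with lengths within $m^{-1/2}$ of $1$, and no other particle is closer to it than $1+\delta$. So Hales' theorem applies to the limit. The second claim follows by contradiction.
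\end{proof}

In a finite separated set we have
\begin{equation}\label{count}
\sum_xs_m(x)^2\le Cm^3\,\CC(X),\qquad \#\{x:s_m(x)^2>1/m\}\le Cm^4\,\CC(X).
\end{equation}

\subsubsection{The stacking chain}

All distances in a Barlow stacking belong to $\mathcal D=\{\sqrt{n/3}:n\in\mathbb N\}$. For $k\ge2$, choose a smooth function $\theta_k$, supported within $\frac1{10}$ of $kh$, which equals $1$ near $kh$ and $0$ near every other point of $\mathcal D$.

Let $z$ be a site in layer $i$ of $B(t)$. The contribution of layer $i\pm j$ to $\sum_{z'}\theta_k(|z-z'|)$ depends only on $j$ and on whether $t_{i\pm j}=t_i$. It does not depend on $t$ if $j\le1$, it equals $\mathbf 1[t_{i\pm k}=t_i]$ if $j=k$, and it vanishes if $j>k$. Solving a triangular system, we find a linear combination $\Theta_k$ of $\theta_2,\dots,\theta_k$ and a number $e_k$ such that
\begin{equation}
n_k(x):=\sum_{y\in X\setminus\{x\}}\Theta_k(|x-y|)-2e_k
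\end{equation}
satisfies, for $X=B(t)$ and $z$ in layer $i$,
\begin{equation}\label{nk}
n_k(z)=\mathbf 1[t_{i+k}=t_i]+\mathbf 1[t_{i-k}=t_i].
\end{equation}
Layer decompositions of this kind are standard; see e.g. \cite{BP}.

\subsubsection{The potentials}\label{sec:pot}

Our potentials have a well, a tail, and a small term acting on the stacking sequence. The \emph{well} is a smooth function $U$ on $(0,\infty)$ with $U(1)=-1$ and
\begin{equation}\label{U}
\begin{gathered}
U\ge1/\delta\ \text{ on }(0,1-\delta],\qquad U=0\ \text{ on }[1+\delta,\infty),\\
U(r)\ge-1+(r-1)^2\ \text{ for }|r-1|<\delta.
\end{gathered}
\end{equation}

The \emph{tail} is built from a continuous radial function $K$ on $\R^3$, with $\int K=1$ and $0\le K(r)\le C(1+r)^{-q}$ for some $q>4$. We require its Fourier transform $\hat K(\xi)=\int K(p)e^{-i\xi\cdot p}dp$ to have compact support in the open ball
\[
\mathbb B=\{|\xi|<4\pi/\sqrt3\}.
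\]
Let $\zeta$ be smooth, supported in $(1-\delta,1+\delta)$ and equal to $1$ near $1$. Set
\begin{equation}
T(r)=K(r)+\frac{r-1}{\sqrt8}\,\zeta(r),\qquad \tau=\frac{\sqrt2-K(0)}2.
\end{equation}
The second term in $T$ will balance the pressure exerted by $K$. The nonzero vectors of the reciprocal lattice of $\Lambda$ have length at least $4\pi/\sqrt3$, and $2\pi/h>4\pi/\sqrt3$. Poisson summation, first in each layer and then over the layers, therefore gives $\sum_{z\in B}K(p-z)=\sqrt2$ for every Barlow stacking $B$ and every $p$. Hence
\begin{equation}\label{tau}
\tfrac12\sum_{z'\in B\setminus\{z\}}T(|z-z'|)=\tau\qquad(z\in B).
\end{equation}
Finally, for $\alpha\ge0$ and couplings $J_k\ge0$, let
\begin{equation}\label{V}
V=U-\alpha T+\sum_{k\ge2}J_k\Theta_k,\qquad e_*=-6-\alpha\tau+\sum_{k\ge2}J_ke_k.
\end{equation}

\begin{theorem}\label{thm3}
Given $U$, $K$ and $\zeta$ as above, there are $\alpha_0>0$ and $j_k>0$ with the following property. If $0\le\alpha\le\alpha_0$ and $0\le J_k\le j_k$ for all $k$, then $e_*<0$, and every finite $X\subset\R^3$ has a separated subset $Y$ such that
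\begin{equation}\label{main}
E(X)\ge e_*\#X+\#(X\setminus Y)+\frac14\,\CC(Y)+\frac12\sum_{k\ge2}J_k\sum_{x\in Y}|n_k(x)|,
\end{equation}
where the $n_k$ are computed in $Y$.
\end{theorem}

\noindent{\bf Remark.} By \eqref{nk} and \eqref{tau}, a site $z$ of any Barlow stacking has energy exactly
\begin{equation}\label{site}
e_*+\frac12\sum_kJ_kn_k(z).
\end{equation}
Thus the last term in \eqref{main} is the Hamiltonian of a three-state antiferromagnetic chain, and no part of it is lost in the bound.

\subsection{Consequences of the lower bound}

We now deduce Theorem \ref{thm1}. Write $\|\cdot\|$ for the distance to the nearest integer. The chain is solved by an elementary argument on colorings of the circle.

\begin{lemma}\label{lm:chain}
A sequence $t$ is Sturmian if and only if $t_i\ne t_j$ whenever $\|(i-j)\gamma\|>\frac13$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Suppose it holds. Since $\gamma$ is irrational, the points $i\gamma$ with a given value of $t_i$ have mutual distances strictly less than $\frac13$. Taking one of them as origin, represent them in $(-\frac13,\frac13)$. Two representatives differ by less than $\frac23$ and have distance less than $\frac13$ on the circle, so they differ by less than $\frac13$. Each of the three classes therefore lies in a closed arc of length $\frac13$. These arcs cover a dense set, so they cover the circle, and their interiors are disjoint.
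\end{proof}

In particular, a local limit of Sturmian stackings is Sturmian. Let $\mathcal F=\{k\ge2:\|k\gamma\|>\frac13\}$. By Lemma \ref{lm:chain} and \eqref{nk}, a Barlow stacking is Sturmian exactly when $n_k$ vanishes on it for all $k\in\mathcal F$.

\emph{Choice of $V$.} Take a well $U$ which equals $Ar^{-12}$ near $0$ and, for some $r_1\in(1,1+\delta)$, satisfies $U''>0$ on $(0,r_1)$, $U''<0$ on $(r_1,1+\delta)$ and $U'''(r_1)<0$. Take $\zeta$ supported in $(1-\delta,r_1)$. In Appendix \ref{appA} we construct a smooth admissible $K$ with $K''>0$ on $[1,\infty)$ and $K\sim{\rm const}\cdot r^{-q}$.

For small $\alpha>0$, the function $(U-\alpha T)''$ is positive to the left of a small neighborhood of $r_1$, strictly decreasing in this neighborhood, and at most $-\alpha K''$ to its right. Put $J_k=0$ for $k\notin\mathcal F$. For $k\in\mathcal F$ choose $J_k\in(0,j_k]$ so small that
\[
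J_k\big(|\Theta_k|+|\Theta_k''|\big)\le2^{-k}\alpha\min\{K''(r),e^{-r}\}
\]
on the support of $\Theta_k$, which is a compact subset of $(\frac32,\infty)$. On bounded intervals $\sum_kJ_k\Theta_k$ is a finite combination of the $\theta_k$, so $V$ is smooth. It has the required asymptotics, and $V''$ has exactly one zero. Thus $V'$ increases from $-\infty$ to a maximum and then decreases to $0$, so it also has exactly one zero.

\emph{Proof of (a).} The first claim is \eqref{site}, and the lower bound on $E_N$ follows from \eqref{main}. Since $q>4$, the part of a separated set inside a ball of radius $L$ interacts with the rest by $O(L^2)$. The $N$ sites of a Sturmian stacking closest to the origin then give the upper bound.

\emph{Proof of (b).} Fix $R$ and $\sigma$. For some $m$, every separated set $Y$ is $(R,\sigma)$-close to a Sturmian stacking at each particle $x$ with
\begin{equation}\label{sturmgood}
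s_m(x)^2+\sum_{|y-x|\le m}\ \sum_{k\in\mathcal F,\,k\le m}|n_k(y)|\le\frac1m.
\end{equation}
Otherwise, by Lemma \ref{lm:limit}, a sequence of counterexamples would converge locally to a Barlow stacking on which $n_k=0$ for all $k\in\mathcal F$. This limit would be Sturmian, a contradiction.

Now take $Y\subset X$ from Theorem \ref{thm3}. By \eqref{count} and \eqref{main}, condition \eqref{sturmgood} fails for at most $C(E(X)-e_*\#X)$ particles of $Y$. A bound of the same form holds for the number of particles within distance $R$ of $X\setminus Y$. At all remaining particles $X$ is $(R,\sigma)$-close to a Sturmian stacking.

\emph{Proof of (c).} Suppose that $X$ is periodic and $e(X)\le e_*$. Apply (b) to the part of $X$ in a ball of radius $L\to\infty$. The fraction of exceptional particles tends to zero, so by periodicity $X$ has none, whatever $R$ and $\sigma$ are. Hence $X$ is a Sturmian stacking, which is impossible.

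Suppose next that minimizers, which are separated by Section \ref{sec:sep}, converge locally to a periodic set $X$. Consider the $n$ particles that converge to the part of $X$ in a large ball. Their energy, including their interaction with the other particles, is eventually at least $ne(X)-Cn^{2/3}$. Replace them by a distant cluster of energy at most $ne_*+Cn^{2/3}$. Since $e(X)>e_*$, this lowers the total energy when $n$ is large, a contradiction. \qed

\medskip

Theorem \ref{thm3} is proved in the next section, and Theorem \ref{thm2} in Appendix \ref{appB}.

\section{Proof of Theorem \ref{thm3}}

We first remove particles that are too close to each other. We then bound the three parts of $V$ separately. The main step is Lemma \ref{lm:tail}, which shows that the tail can gain no more than a constant times the cost of the defects and of the strain.

\subsection{Reduction to separated configurations}\label{sec:sep}

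We take $\alpha_0$ and $j_k$ so small that $\alpha_0|\tau|+\sum_kj_k|e_k|\le1$ and $\alpha_0|T|+\sum_kj_k|\Theta_k|\le(1+r)^{-4}$. Then $e_*<0$, and
\begin{equation}\label{core}
V\ge\delta^{-1}-1\ \text{ on }(0,1-\delta],\qquad V(r)\ge-82(1+r)^{-4}\ \text{ for all }r.
\end{equation}
The following argument is standard \cite{Th,FT}. Let $M$ be the largest number of particles of $X$ in a closed ball of diameter $1-\delta$. If $X$ is not separated, then $M\ge2$. Let $x$ be a particle in such a ball. Every cube of side $\frac12$ contains at most $M$ particles, so \eqref{core} gives
\[
\sum_{y\ne x}V(|x-y|)\ge(M-1)(\delta^{-1}-1)-CM\ge1.
\]
Here $C$ is an absolute constant, and the last inequality is our second and final smallness condition on $\delta$.

Moving $x$ far away would lower the energy, so minimizers are separated. Deleting $x$ lowers $E(X)-e_*\#X$ by at least $1$. After finitely many deletions we reach a separated set $Y$. It therefore suffices to prove \eqref{main} when $X=Y$ is separated. From now on we assume this, and write $N=\#X$ and $\CC=\CC(X)$.

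\subsection{Bounds on the three parts of the energy}

By \eqref{U} and the definition of $c(x)$,
\begin{equation}\label{well}
\sum_{\{x,y\}}U(|x-y|)\ge-6N+\tfrac12\,\CC.
\end{equation}

\begin{lemma}\label{lm:tail}
There is a constant $C_*$, depending only on $K$ and $\zeta$, such that
\[
\sum_{\{x,y\}}T(|x-y|)\le\tau N+C_*\,\CC.
\]
\end{lemma}

\begin{lemma}\label{lm:shell}
For each $k\ge2$ there is a constant $C_k$, independent of $X$, such that
\[
\sum_{\{x,y\}}\Theta_k(|x-y|)\ge e_kN+\frac12\sum_x|n_k(x)|-C_k\,\CC.
\]
\end{lemma}

If we also require $\alpha_0C_*\le\frac18$ and $\sum_kj_kC_k\le\frac18$, the two lemmas and \eqref{well} give \eqref{main}. It remains to prove the lemmas.

\subsection{Proof of Lemma \ref{lm:tail}}

In this subsection all constants may depend on $K$ and $\zeta$, but not on $X$. For a bond $b=\{x,y\}$ we put $\varepsilon_b=|x-y|-1$. We also write $\omega(p)=(1+|p|)^{-4}$.

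\subsubsection{Good and bad particles}

A \emph{cell} is the convex hull of four or six particles whose bonds form the edge graph of a tetrahedron or of an octahedron. In a Barlow stacking the cells are the regular tetrahedra and octahedra of the Delaunay tiling. They meet face to face, and each lies between two consecutive layers. Every site belong to eight tetrahedra and six octahedra, and every bond to two cells of each kind.

Let $m_0$ be a large constant and $s(x)=s_{m_0}(x)$. We call $x$ \emph{good} if $s(x)^2\le1/m_0$, and \emph{bad} otherwise. By \eqref{count}, the number $N_{\rm bad}$ of bad particles satisfies
\begin{equation}\label{bad}
N_{\rm bad}+\sum_xs(x)^2\le C\,\CC.
\end{equation}

\begin{lemma}\label{lm:chart}
There is an absolute constant $C_0$ such that, if $m_0$ is large, for every good $x$ the set $X$ is $(10,C_0s(x))$-close at $x$ to a Barlow stacking $B_x$ that contains $x$.
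\end{lemma}

\begin{proof}
By Lemma \ref{lm:limit}, $X$ is $(15,\sigma)$-close at $x$ to a stacking $B$, where $\sigma$ is as small as we wish. Consider the cells of $B$ that meet the open ball of radius $12$ around $x$. Their vertices are matched with particles, and their edges with bonds satisfying $|\varepsilon_b|\le s(x)$.

Each cell is infinitesimally rigid, being a convex polyhedron with triangular faces \cite{AR}. Any two of our cells are joined by a chain of them in which consecutive cells share a face. The framework formed by all their edges is therefore infinitesimally rigid. Up to congruence there are finitely many such frameworks. For small $\sigma$, the inverse function theorem gives an isometry which brings every vertex within $Cs(x)$ of its particle. A further translation of size at most $Cs(x)$ makes $x$ a site.
\end{proof}

We fix $m_0$ so large that $\sigma_0=C_0m_0^{-1/2}$ is sufficiently small for the arguments below. In particular $2\sigma_0<\delta$, so that near a good $x$ the bonds and cells of $X$ correspond to those of $B_x$.

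\subsubsection{The volume of the good region}

For a good particle $x$, or a site $x$ of a Barlow stacking, let
\[
\chi_x=\frac14\sum_{\text{tetrahedra }Q\ni x}\mathbf 1_Q+\frac16\sum_{\text{octahedra }Q\ni x}\mathbf 1_Q .
\]
The regular cells have volumes $\sqrt2/12$ and $\sqrt2/3$, so $\int\chi_x=1/\sqrt2$ in a stacking. Put $\chi=\sum_{x\text{ good}}\chi_x$. This function is bounded by a constant.

Let $d(p)$ be the distance from $p$ to the nearest bad particle, and suppose that $d(p)>3$. If no particle lies within distance $2$ of $p$, then $\chi=0$ near $p$. Otherwise such a particle $x$ is good, and the cells near $p$ arise from those of $B_x$ by a small displacement of the vertices. They still tile a neighborhood of $p$, because the piecewise affine extension of the displacement has a small Lipschitz constant. All their vertices are good, so $\chi=1$ almost everywhere near $p$. We conclude that
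\begin{equation}\label{const}
\begin{gathered}
\text{on }\{d>3\},\ \chi\text{ is locally constant (a.e.), with values in }\{0,1\},\\
\text{and it equals }1\text{ near every particle in this set.}
\end{gathered}
\end{equation}

Near a regular cell, the edge lengths are smooth coordinates for the shape. By symmetry and scaling, the derivative of the volume with respect to one edge length is $\sqrt2/24$ for the tetrahedron and $\sqrt2/12$ for the octahedron. For a cell with a good vertex $x$, the error of this linear approximation is $O(s(x)^2)$. A bond at distance more than $3$ from all bad particles enters $\int\chi$ through two cells of each kind, hence with coefficient $\sqrt2/4$. There are $O(N_{\rm bad})$ other bonds. Using \eqref{bad}, and then \eqref{const}, we get
\begin{equation}\label{vol}
\int\chi=\frac N{\sqrt2}+\frac{\sqrt2}4\sum_b\varepsilon_b+O(\CC),\qquad \int\chi^2=\int\chi+O(\CC).
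\end{equation}

\subsubsection{Summation layer by layer}

Fix a real radial Schwartz function $\varphi$ with $\hat\varphi\in C_c^\infty(\mathbb B)$ and $\hat\varphi=1$ on the support of $\hat K$. In particular $\int\varphi=1$. Let
\[
f(p)=\sum_{x\in X}\varphi(p-x)
\]
be the smoothed density. In a perfect stacking $f$ is constant. The next lemma expresses this as a local cancellation, which can be used in a good region of any shape. The \emph{star} of a bond consists of its two endpoints and their neighbors.

\begin{lemma}\label{lm:flux}
To every oriented bond $(z,z')$ of every Barlow stacking one can assign a real Schwartz function $G_{zz'}$ such that
\begin{equation}\label{flux}
G_{z'z}=-G_{zz'},\qquad \sum_{z'\sim z}G_{zz'}=\varphi(\cdot-z)-\sqrt2\,\varphi*\chi_z .
\end{equation}
The assignment is local and covariant: if an isometry $g$ maps $(z,z')$ and its star onto a bond $(w,w')$ of a Barlow stacking and its star, then $G_{ww'}=G_{zz'}\circ g^{-1}$.
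\end{lemma}

\begin{proof}
We begin with a division property. Let $u_1,\dots,u_l$ be a basis of bond vectors of an fcc lattice ($l=3$) or of $\Lambda$ ($l=2$). Let $H$ be a real function such that $\hat H\in C_c^\infty(\mathbb B)$ vanishes on $Z=\{\xi:\xi\cdot u_j=0\text{ for all }j\}$. We claim that
\begin{equation}\label{div}
H=\sum_{j=1}^l\big(H_j-H_j(\cdot+u_j)\big),\qquad H_j\text{ real},\quad\hat H_j\in C_c^\infty(\mathbb B).
\end{equation}
The shortest nonzero reciprocal vectors have length $\pi\sqrt6$ in the first case and $4\pi/\sqrt3$ in the second. Hence the functions $1-e^{i\xi\cdot u_j}$ have no common zero in $\mathbb B\setminus Z$. Near a point outside $Z$, we divide $\hat H$ by one of them. Near a point of $Z$, Taylor's formula writes $\hat H$ as a combination of the $\xi\cdot u_j$ with smooth coefficients, and $\xi\cdot u_j/(1-e^{i\xi\cdot u_j})$ is smooth there. A partition of unity, followed by taking real parts, gives \eqref{div}.

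Given \eqref{div}, put $G_{z,z+u_j}=H_j(\cdot-z)=-G_{z+u_j,z}$, and $G=0$ on the other bonds of the lattice. This assignment is antisymmetric and translation covariant, and $\sum_{z'}G_{0z'}=H$.

\emph{The fcc lattice.} The function $H=\varphi-\sqrt2\,\varphi*\chi_0$ has integral zero, so \eqref{div} applies with $l=3$. It is also invariant under the point group. Averaging the resulting assignment over this group, we obtain a solution of \eqref{flux} which is covariant under all symmetries of the lattice. It is thus well defined on every fcc lattice.

\emph{General stackings.} Two consecutive layers lie in a unique fcc lattice, and we use its functions $G$ for the bonds between them. A cubic layer and its two adjacent layers also lie in one fcc lattice, which we use for the bonds within the cubic layer. Then \eqref{flux} holds at all cubic sites.

Let now $0$ be a site of a horizontal hexagonal layer, and let
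\[
H=\varphi-\sqrt2\,\varphi*\chi_0-\sum_{z'\sim0,\ z'\notin\Lambda}G_{0z'} .
\]
Let $H^{\rm c}$ be the same expression for the fcc lattice that contains this layer and the one above it. We obtain $H$ from $H^{\rm c}$ by rotating the cells and bonds below the layer by $\pi$ about the vertical axis. Such a rotation does not change Fourier transforms on that axis, so $\hat H=\hat H^{\rm c}$ there.

On the other hand, $H^{\rm c}$ is the sum of the fcc functions $G_{0u}$ over the six horizontal bond vectors $u$, and $G_{0,-u}=-G_{0u}(\cdot+u)$. So $\hat H^{\rm c}$ vanishes on the vertical axis. We can therefore apply \eqref{div} to $H$ with $l=2$, and this defines $G$ on the bonds within the layer. Finally, we average over the symmetries of the three layers that fix $0$; these leave $H$ invariant. Now \eqref{flux} holds at hexagonal sites too.

It remains to check locality. If one endpoint of a bond is cubic, we have used the fcc lattice generated by this site and its neighbors. If both endpoints are hexagonal, the star determines the direction of the layers, and with it the two or three layers used. In each case the averaging makes the result covariant.
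\end{proof}

We transfer these identities to $X$. For a good $x$ and $y\sim x$, let $G^x_y$ be the function assigned to the bond of $B_x$ that corresponds to $(x,y)$. Up to isometries, only finitely many functions occur. By Lemma \ref{lm:chart}, $\chi_x$ differs from its counterpart in $B_x$ by $O(s(x))$ in $L^1$, and both are supported within distance $2$ of $x$. Hence
\begin{equation}\label{one}
\Big|\varphi(p-x)-\sqrt2\,\varphi*\chi_x(p)-\sum_{y\sim x}G^x_y(p)\Big|\le Cs(x)\,\omega(p-x).
\end{equation}

Suppose that $y$ is good as well. The stars of the bond in $B_x$ and in $B_y$ approximate the same particles, so corresponding sites are within $C_0(s(x)+s(y))\le2\sigma_0$ of each other. Their mutual distances lie in the finite set $\mathcal D\cap[0,3]$, and so they agree exactly if $\sigma_0$ is small. The two stars are thus related by an isometry $g$. Since a star contains a unit tetrahedron,
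\[
|g(p)-p|\le C(s(x)+s(y))(1+|p-x|),
\]
with an absolute constant $C$. Covariance and antisymmetry give $G^y_x=-G^x_y\circ g^{-1}$. As $G^x_y$ is a Schwartz function,
\begin{equation}\label{two}
|G^x_y(p)+G^y_x(p)|\le C(s(x)+s(y))\,\omega(p-x).
\end{equation}

If instead $y$ is bad, then $s(y)>m_0^{-1/2}$, so both $|G^x_y(p)|$ and $|\varphi(p-y)|$ are at most $Cs(y)\omega(p-y)$. In this way the bad particles pay for the terms left over at the boundary of the good region. Summing \eqref{one} over the good particles and using \eqref{two}, we find
\[
|f(p)-\sqrt2\,\varphi*\chi(p)|\le C\sum_{x\in X}s(x)\,\omega(p-x).
\]
Since $X$ is separated, $\sum_x\omega(p-x)\le C$. The Cauchy--Schwarz inequality and \eqref{bad} yield
\begin{equation}\label{L2}
\|f-\sqrt2\,\varphi*\chi\|_2^2\le C\,\CC.
\end{equation}

\subsubsection{Collecting the estimates}

If $d(p)>3$, then by \eqref{const} the function $\chi$ is constant on the ball of radius $d(p)-3$ around $p$. Since $\varphi$ is a Schwartz function with integral one, it follows that
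\[
|\varphi*\chi(p)-\chi(p)|\le C(1+d(p))^{-4},\qquad |\varphi*\chi(x)-1|\le C(1+d(x))^{-4}
\]
for almost every $p$ and every $x\in X$. Moreover, $(1+d(p))^{-4}\le\sum_{y\text{ bad}}\omega(p-y)$. Together with \eqref{bad} and \eqref{L2}, this gives
\[
\|f-\sqrt2\,\chi\|_2^2\le C\,\CC,\qquad \int f\chi=\sum_x\varphi*\chi(x)=N+O(\CC).
\]
Therefore, by \eqref{vol},
\begin{align}
\int f^2&=\|f-\sqrt2\,\chi\|_2^2+2\sqrt2\int f\chi-2\int\chi^2\nonumber\\
&=\sqrt2\,N-\frac1{\sqrt2}\sum_b\varepsilon_b+O(\CC).
\end{align}
Now $K=\varphi*K*\varphi$ and $\|K\|_1=1$, so Young's inequality gives
\[
NK(0)+2\sum_{\{x,y\}}K(x-y)=\int f\,(K*f)\le\int f^2 .
\]
We conclude that
\[
\sum_{\{x,y\}}K(x-y)\le\tau N-\frac1{\sqrt8}\sum_b\varepsilon_b+C\,\CC.
\]
The second term of $T$ contributes $8^{-1/2}\sum_b\varepsilon_b\,\zeta(1+\varepsilon_b)$. Since $\zeta=1$ near $1$, this equals $8^{-1/2}\sum_b\varepsilon_b+O(\CC)$. The linear terms cancel, and Lemma \ref{lm:tail} follows. \qed

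\subsection{Proof of Lemma \ref{lm:shell}}

By definition,
\[
\sum_{\{x,y\}}\Theta_k(|x-y|)=e_kN+\frac12\sum_xn_k(x).
\]
The function $\Theta_k$ is supported in $(\frac32,k)$ and is constant near each point of $\mathcal D$. So there is $\sigma_k>0$ with the following property: if $X$ is $(k+1,\sigma_k)$-close to a Barlow stacking at $x$, then $n_k(x)$ equals its value at the corresponding site. That value is nonnegative by \eqref{nk}. By Lemma \ref{lm:limit} and \eqref{count}, at most $C_k'\,\CC$ particles fail to be close in this sense. At these particles $|n_k(x)|\le C_k''$, because $X$ is separated. Hence $\sum_xn_k(x)\ge\sum_x|n_k(x)|-2C_k'C_k''\,\CC$. \qed

\appendix

\section{A convex band-limited tail}\label{appA}

Let $a=4\pi/\sqrt3$. The infimum of $\int g'^2/\int g^2$ over even real $g\in C_c^\infty(-a/2,a/2)$ is $(\pi/a)^2=3/16$. Choose $g\ge0$ for which this ratio is less than $1$, and let $P_0=\hat g^{\,2}\ge0$. This is an even Schwartz function on $\R$ with $P_0(0)>0$. Its Fourier transform has compact support in $(-a,a)$, and $\int r^2P_0<\int P_0$ by Plancherel's theorem. For $\epsilon>0$ put
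\[
P(r)=P_0(r)+\epsilon\int_0^1P_0(ur)\,u^{q+3}\,du .
\]
Then $P$ is smooth, even and strictly positive, and $P(r)\sim{\rm const}\cdot r^{-q-4}$ as $r\to\infty$. Its Fourier transform still has compact support in $(-a,a)$. For small $\epsilon$ we have $r_0^2:=\int r^2P/\int P<1$. Define
\[
K(r)=\int_r^\infty(u-r)(u^2-r_0^2)P(u)\,du .
\]
The function $K''=(r^2-r_0^2)P$ is even and has integral zero, so $K$ is even. On $(0,\infty)$, the derivative $K'$ decreases from $0$ until $r_0$ and then increases to $0$. Hence $K$ is decreasing and positive there. Also $K''>0$ on $[1,\infty)$ and $K\sim{\rm const}\cdot r^{-q}$.

The one-dimensional Fourier transform $\tilde K$ has compact support in $(-a,a)$, because that of $K''$ does. The three-dimensional transform of $K(|p|)$ is $-2\pi\tilde K'(|\xi|)/|\xi|$, so it has compact support in $\mathbb B$. It remains to normalize $K$ so that its integral over $\R^3$ is one.

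\section{The case of finite range}\label{appB}

We prove Theorem \ref{thm2} by forcing the vertical columns of hcp to become helices with an irrational angle.

Two sites of $B(t)$ that are $k$ layers apart have distance $r$ with $3r^2=2k^2+n$. Here $n$ is an integer of the form $a^2+ab+b^2$, and it is divisible by $3$ exactly when the two layers have the same value of $t$. A nonzero integer of this form contains the prime $2$ to an even power. We need two facts.
\begin{enumerate}
\item[(i)] If layer $i$ is cubic, each site of layer $i-1$ is at distance $\sqrt8$ from a site of layer $i+1$.
\item[(ii)] In hcp the distance $\sqrt8$ does not occur, and for $1\le j\le4$ the distance $2jh$ occurs only between sites on a vertical line.
\end{enumerate}
For (i), take the horizontal offset $\pm4v$, which gives $n=16$. For (ii), we would need $n=24-2k^2$ or $n=8j^2-2k^2$ with $n>0$, or else $n=0$, which only occurs for a vertical pair at distance $2jh$. If $k$ is odd, then $n\equiv2$ mod $4$, which is impossible. If $k$ is even, $n$ must be a multiple of $3$, which leaves $24,72,96,120$. Each of these contains $2$ to an odd power.

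Choose $\sigma\in(0,\delta/2)$ so that distinct points of $\mathcal D\cap[0,8]$ are more than $20\sigma$ apart. By Lemma \ref{lm:limit}, there is $\delta'\in(0,\sigma)$ with the following property. If every particle of a separated set has twelve bonds, all with lengths in $[1-\delta',1+\delta']$, then the set is $(20,\sigma)$-close to a Barlow stacking at every particle.

Fix $\vartheta$ with $\vartheta/\pi$ irrational, and consider the helix
\[
p_n=\big(\tfrac{\delta'}2\cos n\vartheta,\ \tfrac{\delta'}2\sin n\vartheta,\ 2nh\big),\qquad \ell_j=|p_j-p_0| .
\]
Let $V=U_0+W_0$, with smooth functions $U_0$ and $W_0$ chosen as follows.
\begin{itemize}
\item $U_0\ge1/\delta$ on $[0,1-\delta]$ and $U_0=0$ on $[1+\delta,\infty)$. Moreover $U_0\ge-1$, with equality exactly on $[1-\delta',1+\delta']$.
\item $W_0\ge0$ is supported within $3\sigma$ of the five numbers $\sqrt8,2h,4h,6h,8h$. It vanishes at $\ell_1,\dots,\ell_4$, and is positive at all other points within $2\sigma$ of these five numbers.
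\end{itemize}

Translate the $k$-th layer of hcp by $\frac{\delta'}2(\cos\frac{k\vartheta}2,\sin\frac{k\vartheta}2,0)$. Distances change by at most $\delta'$, and each vertical column becomes a copy of the helix. By (ii), every particle of the resulting set has energy $-6$. Conversely, every particle of a separated set has energy at least $-6$, and Section \ref{sec:sep} applies because \eqref{core} holds. Hence $E_N/N\to-6$.

Suppose that $X$ is periodic and $e(X)\le-6$. Then $X$ is separated, since otherwise the procedure of Section \ref{sec:sep} would delete a positive fraction of the particles in a large ball, giving $e(X)>-6$. So every particle has energy exactly $-6$. It therefore has twelve bonds with lengths in $[1-\delta',1+\delta']$, and $W_0$ vanishes on all pairs. Thus $X$ is $(20,\sigma)$-close to a Barlow stacking at each particle $x$. By (i), this stacking has no cubic layer within distance $10$ of $x$, so it agrees with hcp there.

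By (ii), each particle has exactly two others at a distance within $2\sigma$ of $2h$. Following these links, we obtain a sequence $(x_n)_{n\in\Z}$ in $X$ in which any five consecutive terms correspond to consecutive sites of a vertical column. Since $W_0$ vanishes on all pairs, $|x_{n+j}-x_n|=\ell_j$ for $1\le j\le4$. So $x_n,\dots,x_{n+4}$ is the image of $p_n,\dots,p_{n+4}$ under an isometry. Four consecutive points of the helix are affinely independent, so this isometry does not depend on $n$.

The vectors $x_{n+1}-x_n$ therefore take infinitely many values, all of length $\ell_1$. A periodic set has only finitely many difference vectors of a given length. This contradiction proves Theorem \ref{thm2}. \qed

\end{document}
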